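\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\LL{\mathbb{L}}
\newcommand\OO{\mathcal{O}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cX{\mathcal{X}}
\DeclareMathOperator{\elw}{elw}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Neg}{Neg}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\setcounter{tocdepth}{1}

\title[On Esnault--Levine--Wittenberg indices]{On the sequence of Esnault--Levine--Wittenberg indices over fields of characteristic 0}
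\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We use iterated generic linkage to show that every nonzero finitely generated invariant ideal of the Lazard ring is the ideal of cobordism classes supported on some smooth projective variety. As a consequence we determine all sequences of Esnault--Levine--Wittenberg indices in characteristic 0, which answers a question of Esnault. The answer conjectured by Koll\'ar is correct only up to dimension 2. From dimension 5 on, no list of divisibility relations between pairs of indices describes the possible sequences.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a nonempty proper scheme over a field. For $r\geq0$, let $\elw_r(X)$ be the greatest common divisor of the Euler characteristics of the coherent sheaves on $X$ whose support has dimension at most $r$. These invariants originate in the work of Esnault, Levine and Wittenberg \cite{ELW} and were studied systematically by Koll\'ar \cite{Kol}. The first of them is the index of $X$, that is, the greatest common divisor of the degrees of its closed points. The last one divides $\chi(X,\OO_X)$, so it equals $1$ for smooth rationally connected varieties in characteristic 0.

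Esnault asked which sequences of integers arise in this way. Let
\[
\mu_r=\prod_p p^{\lfloor r/(p-1)\rfloor}
\]
be the denominator of the Todd class in dimension $r$. The question is recorded in \cite[\S4]{Kol}, together with a conjectural answer.

\begin{conjecture}[Koll\'ar, 2013]\label{conj:kollar}
Positive integers $e_0,\dots,e_n$ are the indices $\elw_0(X),\dots,\elw_n(X)$ of a proper scheme (or of a smooth proper variety) $X$ of dimension $n$ over some field if and only if $e_r\mid e_{r-1}$ and $e_0\mid\mu_re_r$ for $1\leq r\leq n$.
\end{conjecture}

The first condition is clearly necessary. The second is necessary in characteristic 0 by the Riemann--Roch theorem \cite{ELW,Kol}; see \cite{Zai,Hau} for the related degree formulas.

In this paper we answer Esnault's question in characteristic 0. It is not hard to find a constraint that Conjecture \ref{conj:kollar} omits (Remark \ref{rem:duality}). The difficulty is to identify all the constraints. This requires varieties that carry prescribed cycles and no others.

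\subsection{Algebraic cobordism}
We first solve a finer problem. Let $\LL=\bigoplus_{r\geq0}\LL_r$ be the Lazard ring. In characteristic 0 it is the cobordism ring of smooth projective varieties, graded by dimension \cite{LM}. For a proper scheme $X$, let $I(X)\subseteq\LL$ be the ideal generated by the classes of the smooth projective varieties that admit a morphism to $X$. This ideal determines all the indices $\elw_r(X)$. It is \emph{invariant}, that is, homogeneous and stable under the Landweber--Novikov operations. Our first result says that there is no other restriction, apart from a bound on the degrees of the generators.

\begin{theorem}\label{thm:ideals}
Let $k$ be a field of characteristic 0, let $n\geq1$, and let $I\subseteq\LL$ be a nonzero ideal. The following are equivalent.
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item\label{item:ideals:variety} $I=I(X)$ for a smooth projective geometrically connected variety $X$ of dimension $n$ over a finitely generated purely transcendental extension of $k$.
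\item\label{item:ideals:invariant} $I$ is invariant, and it is generated by homogeneous elements of degree $<n$ together with at most one element of degree $n$.
\end{enumerate}
\end{theorem}

The nonzero finitely generated invariant prime ideals $(p,v_1,\dots,v_m)$ were classified by Landweber \cite{Lan}. They are known to come from varieties, for instance from Pfister quadrics when $p=2$ \cite{VY}.

To prove Theorem \ref{thm:ideals} we start from an arbitrary variety in a given cobordism class, and we replace it repeatedly by a smooth model of its generic link. Each step changes the cobordism class only by a sign and by lower order terms, while it raises the codimension of all unwanted cycles by one. After finitely many steps no unwanted cycle is left. Linkage and generic linkage are due to Peskine--Szpiro \cite{PS} and Huneke--Ulrich \cite{HU}. The idea of removing cycles by means of blow-ups and generic complete intersections over purely transcendental extensions appears in Vishik's work on isotropic Chow groups \cite{Vis}, which is the closest precedent for our method. The assumption on the characteristic comes from the use of algebraic cobordism and of resolution of singularities. We do not classify the sequences that occur in positive characteristic.

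\subsection{Classification of the sequences}
Let $\beta,b_1,b_2,\dots$ be variables. For $m\geq1$ put
\[
P_m=\sum_{j=0}^m\beta^{m-j}\cdot\bigl(\text{coefficient of $x^j$ in }(1+b_1x+b_2x^2+\cdots)^{m+1}\bigr).
\]
Thus $P_1=\beta+2b_1$ and $P_2=\beta^2+3\beta b_1+3b_1^2+3b_2$. Let $V_r$ be the $\QQ$-vector space spanned by the products $P_{m_1}\cdots P_{m_l}$ with $m_1+\dots+m_l=r$.

\begin{theorem}\label{thm:sequences}
Let $n\geq1$, and let $e_0,\dots,e_n$ be positive integers such that $e_r\mid e_{r-1}$ for $1\leq r\leq n$. The following are equivalent.
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item\label{item:seq:scheme} There is a proper scheme $X$ over a field of characteristic 0 with $\elw_r(X)=e_r$ for $0\leq r\leq n$.
\item\label{item:seq:variety} For every field $k$ of characteristic 0, there is a smooth projective geometrically connected variety $X$ of dimension $n$ over a finitely generated purely transcendental extension of $k$ with $\elw_r(X)=e_r$ for $0\leq r\leq n$.
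\item\label{item:seq:linear} For $1\leq r\leq n$, the space $V_r$ contains a polynomial of the form
\[
e_r\beta^r+\sum_{s=0}^{r-1}e_s\beta^sf_s,\qquad f_s\in\ZZ[b_1,b_2,\dots].
\]
\end{enumerate}
\end{theorem}

We call such sequences \emph{realizable}. Condition \ref{item:seq:linear} is a finite system of linear equations in the integer coefficients of the $f_s$, so realizability can be decided effectively. In several cases the system can be solved in closed form. Let $\nu_p$ denote the $p$-adic valuation, and put
\[
m_r=2\ \text{ for $r$ odd},\qquad m_2=12,\qquad m_r=2\prod_{(p-1)\mid r}p^{1+\nu_p(r)}\ \text{ for $r\geq4$ even}.
\]
For example, $m_4=240$ and $m_6=504$.

\begin{theorem}\label{thm:explicit}
Let $e_0,\dots,e_n$ be positive integers such that $e_r\mid e_{r-1}$ for $1\leq r\leq n$.
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item\label{item:explicit:necessary} If the sequence is realizable, then
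\begin{equation}\label{eq:conditions}
e_0\mid\mu_re_r\quad\text{and}\quad e_{r-1}\mid m_re_r\qquad\text{for }1\leq r\leq n.
\end{equation}
The constants $m_r$ are optimal: the sequence $(m_r,\dots,m_r,1)$ with $r+1$ terms is realizable.
\item\label{item:explicit:sufficient} Assume that $n\leq4$, or that $p^2>n+1$ for every prime factor $p$ of $e_0/e_n$. Then \eqref{eq:conditions} implies that the sequence is realizable.
\item\label{item:explicit:five} The sequences $(32,16,16,8,2,1)$ and $(32,32,8,4,2,1)$ are realizable, but their termwise least common multiple $(32,32,16,8,2,1)$ is not.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:kollar}
For fields of characteristic 0, Conjecture \ref{conj:kollar} holds for $n\in\{1,2\}$ and fails for every $n\geq3$. For $n\geq5$, the set of realizable sequences is not defined by any collection of conditions of the form $e_s\mid c\,e_r$.
\end{cor}

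Generic links are studied in Section \ref{sec:links}, and Theorem \ref{thm:ideals} is deduced in Section \ref{sec:ideals}. Section \ref{sec:reformulation} contains the proof of Theorem \ref{thm:sequences}, and Section \ref{sec:explicit} those of Theorem \ref{thm:explicit} and Corollary \ref{cor:kollar}.

\section{Notation and basic properties}\label{sec:notation}

All fields have characteristic 0, except in Remark \ref{rem:duality}. Varieties need not be connected or equidimensional. We write $\LL_+=\bigoplus_{r>0}\LL_r$.

For a smooth quasi-projective variety $Y$ over a field $k$, we denote by $\Omega^*(Y)$ its algebraic cobordism ring, graded by codimension. We use the following results of \cite{LM}.
\begin{itemize}
\item One has $\Omega^{-r}(\spec k)=\LL_r$, compatibly with field extensions. This group is free of finite rank, and it is generated by classes $[Y]$ of smooth projective varieties of dimension $r$. Moreover, $\LL\otimes\QQ$ is the polynomial ring on the classes $[\PP^m]$, $m\geq1$.
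\item There are pull-backs and projective push-forwards, which satisfy the projection formula and transversal base change. The projective bundle formula, homotopy invariance for vector bundles and the right exact localization sequence hold. For $Y$ projective we write $\int_Y\colon\Omega^*(Y)\to\LL$ for the push-forward. Its image is $I(Y)$.
\item Vector bundles have Chern classes, and a monomial in them of degree $>\dim Y$ vanishes. The first Chern class of a tensor product of line bundles is computed by the universal formal group law. If $i\colon D\to Y$ is a smooth divisor, then $c_1(\OO(D))=i_*1$.
\item The $\LL$-module $\Omega^*(Y)$ is generated by the classes of resolutions of the integral closed subschemes of $Y$, with one resolution chosen for each subscheme \cite[Theorem 4.4.7]{LM}. Hence, for $Y$ projective, $I(Y)$ is generated in degrees $\leq\dim Y$. If $Y$ is also connected, then $I(Y)$ is generated by $[Y]$ and elements of degree $<\dim Y$.
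\end{itemize}
Let $F^j\Omega^*(Y)$ be the submodule of the classes that are pushed forward from closed subsets of codimension $\geq j$. It vanishes for $j>\dim Y$.

For a vector bundle $T$ with Chern roots $x_i$, define $c_\omega(T)$ by
\[
\prod_i(1+b_1x_i+b_2x_i^2+\cdots)=\sum_\omega c_\omega(T)\,b^\omega .
\]
Here $\omega=(\omega_1,\omega_2,\dots)$ runs over the partitions and $b^\omega=b_{\omega_1}b_{\omega_2}\cdots$. The definition extends to virtual bundles. The classes $c_\omega(T)$ span the ring generated by the Chern classes of $T$.

The formula $s_\omega[Y]=\int_Yc_\omega(T_Y)$ defines additive maps $s_\omega\colon\LL_r\to\LL_{r-|\omega|}$. They form a basis of the Landweber--Novikov algebra; the usual basis is defined with $-T_Y$ in place of $T_Y$. The map $\sum_\omega s_\omega b^\omega$ is a ring homomorphism, and $s_{\omega'}s_\omega$ is an integral combination of operations of degree $|\omega|+|\omega'|$ \cite[Part I]{Ada}. Hence, for homogeneous $z\in\LL$, the elements $s_\omega z$ generate an invariant ideal.

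Let $\Td\colon\LL\to\ZZ[\beta]$ be the Todd genus, $\Td[Y]=\chi(Y,\OO_Y)\beta^{\dim Y}$. It classifies the multiplicative formal group law $x+y-\beta xy$. Consider the ring homomorphism
\[
\kappa\colon\LL\to\ZZ[\beta,b_1,b_2,\dots],\qquad \kappa(z)=\sum_\omega\Td(s_\omega z)\,b^\omega .
\]
The Euler sequence gives $\kappa[\PP^m]=P_m$, so $V_r=\kappa(\LL_r\otimes\QQ)$. The coefficients of $\kappa(z)$ are the $K$-theoretic characteristic numbers of $z$.

\begin{theorem}[Hattori \cite{Hat}, Stong \cite{Sto}]\label{thm:HS}
An element $z\in\LL_r\otimes\QQ$ belongs to $\LL_r$ if and only if $\kappa(z)$ has integer coefficients.
\end{theorem}

\begin{lemma}\label{lem:elw}
Let $X$ be a nonempty proper scheme over a field. Then $I(X)$ is invariant, and $\Td(I(X)_r)=\elw_r(X)\,\ZZ\beta^r$ for all $r\geq0$.
\end{lemma}
\begin{proof}
The group $I(X)_r$ is generated by the classes of smooth projective varieties $Z$ of pure dimension $r$ with a morphism $f\colon Z\to X$. For such $Z$ we have $s_\omega[Z]\in I(Z)\subseteq I(X)$. Moreover, $\chi(Z,\OO_Z)=\sum_j(-1)^j\chi(X,R^jf_*\OO_Z)$ is divisible by $\elw_r(X)$.

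Conversely, by d\'evissage, $\elw_r(X)$ is the greatest common divisor of the numbers $\chi(Z,\OO_Z)$ for $Z\subseteq X$ integral of dimension $\leq r$. Let $\widetilde Z\to Z$ be birational with $\widetilde Z$ smooth and projective. Then $\chi(\widetilde Z,\OO_{\widetilde Z})-\chi(Z,\OO_Z)$ is an integral combination of Euler characteristics of sheaves whose support has dimension $<\dim Z$. By induction on $r$, the numbers $\chi(\widetilde Z,\OO_{\widetilde Z})$ have the same greatest common divisor. They are the Todd genera of the varieties $\widetilde Z\times\PP^{r-\dim Z}$.
\end{proof}

\begin{lemma}\label{lem:divisible}
Let $M$ and $N$ be positive integers. If $d$ is sufficiently divisible, then $c_1(A^{\otimes d})\in M\Omega^*(Y)$ for every line bundle $A$ on a smooth projective variety $Y$ of dimension $\leq N$.
\end{lemma}
\begin{proof}
We have $c_1(A^{\otimes d})=[d](c_1(A))$, where $[d](x)=\exp(d\log x)$ is the $d$-series of the universal formal group law. Each coefficient of this series is a polynomial in $d$ over $\LL\otimes\QQ$ without constant term. Only the coefficients of $x,\dots,x^N$ matter.
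\end{proof}

We call a power series $f=\sum_jf_jx^j$ \emph{balanced} if $f_j\in\LL_j$ for all $j$.

\begin{lemma}\label{lem:pushforward}
Let $\cN$ be a globally generated vector bundle of rank $\rho$ on a smooth projective variety $Y$. Let $\pi\colon E\to Y$ be the bundle of lines in $\cN$, and let $\lambda=c_1(\OO_E(1))$. Then every class $\pi_*(\lambda^j)$ is an $\LL$-linear combination of the classes $c_\omega(\cN)$. If $f$ is balanced, then
\[
\pi_*\bigl(f(\lambda)\lambda^{\rho-1}\bigr)=f_0+\sum_{\omega\neq\emptyset}a_\omega c_\omega(\cN)\qquad\text{with }a_\omega\in\LL_{|\omega|}.
\]
\end{lemma}
\begin{proof}
By base change we may assume that $\cN$ is the universal quotient bundle on a Grassmannian $Y$. Then $\Omega^*(Y)$ is spanned over $\LL$ by the classes $c_\omega(\cN)$. The displayed class has codimension $0$, so it can be written as $\sum_\omega a_\omega c_\omega(\cN)$ with $a_\omega\in\LL_{|\omega|}$. Restriction to a rational point gives $a_\emptyset=\int_{\PP^{\rho-1}}f(\lambda)\lambda^{\rho-1}=f_0$.
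\end{proof}

\begin{lemma}\label{lem:generic}
Let $W$ be a smooth projective $k$-variety and $S$ a finite-dimensional $k$-vector space, viewed as an affine space. Let $\cX\subseteq W\times S$ be a vector subbundle, and let $X$ be the generic fibre of $\cX\to S$. Then the pull-back $\Omega^*(W)\to\Omega^*(X)$ is surjective and maps $F^j\Omega^*(W)$ into $F^j\Omega^*(X)$. In particular, $I(W)$ does not change under finitely generated purely transcendental extensions of $k$.
\end{lemma}
\begin{proof}
Homotopy invariance gives $\Omega^*(W)\cong\Omega^*(\cX)$. A smooth variety that is projective over $X$ spreads out over a dense open subset of $S$. Hence its class comes from $\Omega^*(\cX)$ by the localization sequence. The morphism $X\to W$ is flat, so inverse images of closed subsets of codimension $\geq j$ have codimension $\geq j$. The last assertion is the case $\cX=W\times S$.
\end{proof}

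\section{Generic links}\label{sec:links}

In this section we fix an invariant ideal $I\subseteq\LL$ and a positive integer $M\in I$.

\subsection{Construction}\label{sec:construction}
Let $n\geq1$, and let $Y$ be a nonempty smooth projective $k$-variety whose components have dimension $\leq n$. By Lemma \ref{lem:divisible} there is an embedding $Y\subseteq\PP^N_k$, with $N\geq n+2$, such that $h=c_1(\OO(1))$ satisfies
\begin{equation}\label{eq:h}
h|_Y\in M\Omega^*(Y).
\end{equation}
The normal bundle $\cN$ of $Y$ is globally generated. Let $\sigma\colon W\to\PP^N_k$ be the blow-up of $Y$, with exceptional divisor $i\colon E\to W$. Let $\pi\colon E\to Y$ be the projection, and let $\lambda=c_1(\OO_E(1))$, where $\OO_E(1)=\OO_W(-E)|_E$.

Again by Lemma \ref{lem:divisible}, we can choose $d$ such that $c_1(\sigma^*\OO(d))\in M\Omega^*(W)$ and
\[
\cL=\sigma^*\OO(d)\otimes\OO_W(-E)
\]
is very ample. Put $c=N-n$, $S=H^0(W,\cL)^{\oplus c}$ and $K=k(S)$.

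\begin{defin}
A \emph{generic link of $Y$ of dimension $n$} is the common zero locus $X\subseteq W_K$ of the $c$ generic sections of $\cL$.
\end{defin}

By Bertini's theorem, $X$ is smooth, projective and geometrically connected of dimension $n$ over $K$. The universal zero locus in $W\times S$ is a vector subbundle. So by Lemma \ref{lem:generic} every class on $X$ has the form $\alpha|_X$ with $\alpha\in\Omega^*(W)$.

Write the inverse for the universal formal group law as $xg(x)$, and put $G(x)=g(xg(x))$. The series $g$ and $G$ are balanced, and $g(0)=G(0)=-1$. For $\gamma\in\Omega^*(E)$ we have
\begin{equation}\label{eq:self}
i^*i_*\gamma=c_1(\OO_E(-1))\,\gamma=\lambda g(\lambda)\,\gamma .
\end{equation}

\begin{lemma}\label{lem:formula}
For every $\alpha\in\Omega^*(W)$,
\[
\int_X\alpha|_X\equiv\int_EG(\lambda)\,\lambda^{c-1}\,i^*\alpha\pmod{M\LL}.
\]
\end{lemma}
\begin{proof}
The left-hand side equals $\int_Wc_1(\cL)^c\alpha$. Let $\varepsilon=c_1(\OO_W(E))=i_*1$. By the choice of $d$,
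\[
c_1(\cL)\equiv c_1(\OO_W(-E))=\varepsilon g(\varepsilon)\pmod{M\Omega^*(W)}.
\]
Since $i^*\varepsilon=\lambda g(\lambda)$, the projection formula gives $\varepsilon g(\varepsilon)=i_*G(\lambda)$. Applying it again, we get $c_1(\OO_W(-E))^c\alpha=i_*(G(\lambda)\lambda^{c-1}i^*\alpha)$.
\end{proof}

\subsection{Negligible classes}

\begin{defin}
Let $Y$ be a smooth projective variety. A class $\gamma\in\Omega^*(Y)$ is \emph{negligible} if $\int_Yc_\omega(T_Y)\gamma\in I$ for all partitions $\omega$, including the empty one. We denote by $\Neg(Y)$ the $\LL$-module of negligible classes.
\end{defin}

Clearly $M\Omega^*(Y)\subseteq\Neg(Y)$. As $I$ is invariant, $1\in\Neg(Y)$ if and only if $[Y]\in I$. If every class on $Y$ is negligible, then $I(Y)\subseteq I$.

\begin{prop}\label{prop:step}
Let $Y$ be a nonempty smooth projective variety of pure dimension $n\geq1$ with $[Y]\in I$, and let $X$ be a generic link of $Y$ of dimension $n$.
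\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item\label{item:step:class} We have $[X]\equiv-[Y]\pmod{\LL_+I}$. In particular, $[X]\in I$.
\item\label{item:step:codim} If $\Omega^*(Y)=\Neg(Y)+F^j\Omega^*(Y)$, then $\Omega^*(X)=\Neg(X)+F^{j+1}\Omega^*(X)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $C_Y\subseteq\Omega^*(Y)$ be the sum of $M\Omega^*(Y)$ and the $\LL$-span of the classes $c_\omega(T_Y)$. It is a subalgebra, and $\int_Y$ maps $C_Y\cdot\Neg(Y)$ into $I$. In $K_0(Y)$ we have $\cN=(N+1)\OO_Y(1)-\OO_Y-T_Y$. Hence \eqref{eq:h} shows that the Chern classes of $\cN$ lie in $C_Y$.

The bundle $\cN$ has rank $c$. By Lemmas \ref{lem:formula} and \ref{lem:pushforward},
\[
[X]\equiv-[Y]+\sum_{\omega\neq\emptyset}a_\omega\int_Yc_\omega(\cN)\pmod{M\LL_n},\qquad a_\omega\in\LL_+ .
\]
The integrals belong to $I$, because $1\in\Neg(Y)$. Since $n\geq1$, we also have $M\LL_n\subseteq\LL_+I$. This proves \ref{item:step:class}.

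Let $C_E\subseteq\Omega^*(E)$ be the sum of $M\Omega^*(E)$ and the algebra generated by $\lambda$ and $\pi^*C_Y$. Lemma \ref{lem:pushforward} and the projection formula give $\pi_*C_E\subseteq C_Y$. We claim that for $\alpha\in\Omega^*(W)$,
\begin{equation}\label{eq:claim}
i^*\alpha\in C_E\cdot\pi^*\Neg(Y)\quad\Longrightarrow\quad\alpha|_X\in\Neg(X).
\end{equation}
Indeed, $T_X$ is the restriction of the virtual bundle $\tau=T_W-\cL^{\oplus c}$. In $K_0(E)$,
\[
i^*\tau=\pi^*T_Y+\pi^*\cN\otimes\OO_E(1)-\OO_E+\OO_E(-1)-c\cdot\pi^*\OO_Y(d)\otimes\OO_E(1).
\]
By the splitting principle, the Chern classes of $\pi^*\cN\otimes\OO_E(1)$ are polynomials over $\LL$ in $\lambda$ and the Chern classes of $\pi^*\cN$. The Chern classes of the other terms also lie in $C_E$. Thus $i^*c_\omega(\tau)\in C_E$ for all $\omega$. By Lemma \ref{lem:formula},
\[
\int_Xc_\omega(T_X)\,\alpha|_X\equiv\int_Y\pi_*\bigl(G(\lambda)\lambda^{c-1}\cdot i^*c_\omega(\tau)\cdot i^*\alpha\bigr)\pmod{M\LL}.
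\]
The integrand on the right lies in $C_Y\cdot\Neg(Y)$, so the integral lies in $I$. This proves \eqref{eq:claim}.

Since $W\smallsetminus E$ is open in $\PP^N_k$, localization and the projective bundle formula show that the $\LL$-module $\Omega^*(W)$ is generated by the classes
\[
\sigma^*h^l\qquad\text{and}\qquad i_*(\lambda^l\pi^*\gamma),\qquad l\geq0,\ \gamma\in\Omega^*(Y).
\]
Their restrictions generate $\Omega^*(X)$. Under the assumption of \ref{item:step:codim} it suffices to treat three cases.

Let $\alpha=\sigma^*h^l$. Then $i^*\alpha=\pi^*(h^l|_Y)$. The class $h^l|_Y$ is negligible, because $[Y]\in I$ if $l=0$, and by \eqref{eq:h} if $l>0$. So $\alpha|_X\in\Neg(X)$ by \eqref{eq:claim}.

Let $\alpha=i_*(\lambda^l\pi^*\gamma)$ with $\gamma\in\Neg(Y)$. Then $\alpha|_X\in\Neg(X)$ by \eqref{eq:self} and \eqref{eq:claim}.

Finally, let $\alpha=i_*(\lambda^l\pi^*\gamma)$, where $\gamma$ comes from a closed subset $Z\subseteq Y$ of codimension $\geq j$. Then $\alpha$ comes from $\pi^{-1}(Z)$, which has codimension $\geq j+1$ in $W$. So $\alpha|_X\in F^{j+1}\Omega^*(X)$ by Lemma \ref{lem:generic}.
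\end{proof}

\begin{cor}\label{cor:one_class}
Let $r\geq1$ and $z\in I\cap\LL_r$. Over some finitely generated purely transcendental extension of $k$ there is a smooth projective geometrically connected variety $X$ of dimension $r$ such that
\[
I(X)\subseteq I\qquad\text{and}\qquad[X]\equiv\pm z\pmod{\LL_+I}.
\]
\end{cor}
\begin{proof}
Write $z$ as an integral combination of classes of smooth projective $k$-varieties of dimension $r$. Add multiples of $M$ to make the coefficients positive, and take the disjoint union. This gives a nonempty variety $X_0$ of pure dimension $r$ with $[X_0]\equiv z\pmod{M\LL_r}$.

For $j\geq0$, let $X_{j+1}$ be a generic link of $X_j$ of dimension $r$. Since $\Omega^*(X_0)=F^0\Omega^*(X_0)$, Proposition \ref{prop:step} and induction give
\[
[X_j]\equiv(-1)^jz\pmod{\LL_+I},\qquad\Omega^*(X_j)=\Neg(X_j)+F^j\Omega^*(X_j).
\]
Hence every class on $X=X_{r+1}$ is negligible.
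\end{proof}

\section{Realization of invariant ideals}\label{sec:ideals}

In this section we combine the varieties of Corollary \ref{cor:one_class} into a single one by a further link.

\begin{proof}[Proof of Theorem \ref{thm:ideals}]
The implication \ref{item:ideals:variety} $\Rightarrow$ \ref{item:ideals:invariant} follows from Lemma \ref{lem:elw} and the description of the generators of $I(X)$ in Section \ref{sec:notation}.

Assume \ref{item:ideals:invariant}. A nonzero homogeneous element of $I$ has a nonzero Chern number, and this number lies in $I$ by invariance. So $I\cap\ZZ=M\ZZ$ with $M>0$. Choose homogeneous elements $z_1,\dots,z_m$ that generate $I$ together with $M$. We can assume that their degrees $r_1,\dots,r_m$ lie between $1$ and $n$, and that at most one of them equals $n$.

We apply Corollary \ref{cor:one_class} to $z_1,\dots,z_m$ in turn, enlarging $k$ each time. By the last assertion of Lemma \ref{lem:generic}, we obtain varieties $Y_1,\dots,Y_m$ over a common field such that
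\[
\dim Y_a=r_a,\qquad I(Y_a)\subseteq I,\qquad[Y_a]\equiv\pm z_a\pmod{\LL_+I}.
\]
Adjoin one more variable $t$, and denote the resulting field again by $k$. Let $Y_0=\spec k(t^{1/M})$ and $r_0=0$, so that $I(Y_0)=M\LL$. Let $X$ be a generic link of dimension $n$ of $Y=Y_0\sqcup\dots\sqcup Y_m$. We use the notation of Section \ref{sec:construction}, and we write $i_a\colon E_a\to W$ for the part of $E$ over $Y_a$. It is a projective bundle over $Y_a$ of relative dimension $N-r_a-1$.

Lemma \ref{lem:formula} gives $I(X)\subseteq I(Y)+M\LL\subseteq I$. We prove the opposite inclusion.

The divisor $E_0$ is a projective space of dimension $N-1$ over $k(t^{1/M})$, and $\cL$ restricts to $\OO(1)$ on it. Since $c\leq N-1$, the intersection of $X$ with $(E_0)_K$ is a nonempty linear subspace. Thus $X$ has a point over $K(t^{1/M})$, and $M\in I(X)$.

Suppose that $1\leq r_a<n$, and let $\alpha=i_{a*}(\lambda^{n-r_a-1})$. By Lemma \ref{lem:formula} and \eqref{eq:self},
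\[
\int_X\alpha|_X\equiv\int_{E_a}G(\lambda)g(\lambda)\,\lambda^{N-r_a-1}\pmod{M\LL}.
\]
The series $Gg$ is balanced with constant term $1$. By Lemma \ref{lem:pushforward}, the right-hand side is congruent to $[Y_a]$ modulo $\LL_+I(Y_a)$. Hence $z_a\in I(X)+\LL_+I$.

Suppose that $r_a=n$. By Lemma \ref{lem:formula},
\[
[X]\equiv\sum_{a'=0}^m\int_{E_{a'}}G(\lambda)\lambda^{c-1}\pmod{M\LL}.
\]
For $a'\neq a$ the summand is an element of $I(Y_{a'})$ of degree $n>\dim Y_{a'}$, so it lies in $\LL_+I$. For $a'=a$ it is congruent to $-[Y_a]$ modulo $\LL_+I$, by Lemma \ref{lem:pushforward}. Again $z_a\in I(X)+\LL_+I$.

We have shown that $I=I(X)+\LL_+I$. Both ideals $I$ and $I(X)$ are homogeneous, so $I=I(X)$ by induction on the degree.
\end{proof}

\section{Reformulation of Esnault's question}\label{sec:reformulation}

In this section we pass from ideals to sequences.

\begin{proof}[Proof of Theorem \ref{thm:sequences}]
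The implication \ref{item:seq:variety} $\Rightarrow$ \ref{item:seq:scheme} is trivial.

Assume \ref{item:seq:scheme}. By Lemma \ref{lem:elw} there is $z\in I(X)_r$ with $\Td(z)=e_r\beta^r$. By the same lemma, $\Td(s_\omega z)\in e_s\ZZ\beta^s$ for $s=r-|\omega|$. Thus $\kappa(z)\in V_r$ has the form required in \ref{item:seq:linear}.

Assume \ref{item:seq:linear}. The given polynomial in $V_r$ equals $\kappa(z_r)$ for some $z_r\in\LL_r\otimes\QQ$, and $z_r\in\LL_r$ by Theorem \ref{thm:HS}. Let $I$ be the ideal generated by $e_0$ and the elements $s_\omega z_r$, for all $\omega$ and $1\leq r\leq n$. It is invariant, and all these generators except $z_n$ have degree $<n$.

A generator of degree $s$ has Todd genus in $e_s\ZZ\beta^s$. Since $e_r\mid e_s$ for $s\leq r$, we get $\Td(I_r)\subseteq e_r\ZZ\beta^r$ for $0\leq r\leq n$. Equality holds because $e_0\in I$ and $\Td(z_r)=e_r\beta^r$. Now \ref{item:seq:variety} follows from Theorem \ref{thm:ideals} and Lemma \ref{lem:elw}.
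\end{proof}

\subsection{A local criterion}
The linear system of Theorem \ref{thm:sequences} becomes much smaller after localization at a prime $p$. We use the theory of $p$-typical formal group laws as presented in \cite[Appendix A2]{Rav}.

Let $BP_*=\ZZ_{(p)}[v_1,v_2,\dots]$ be the ring that classifies $p$-typical laws, where $v_j$ is the Hazewinkel generator, of degree $p^j-1$. Let $\varphi\colon BP_*\to\ZZ_{(p)}[\beta]$ be given by $\varphi(v_1)=\beta^{p-1}$ and $\varphi(v_j)=0$ for $j\geq2$. It classifies the law with logarithm $\sum_j\beta^{p^j-1}x^{p^j}/p^j$, which is the $p$-typification of the multiplicative law. Let
\[
\theta\colon BP_*\to\ZZ_{(p)}[\beta,t_1,t_2,\dots]
\]
be the right unit $BP_*\to BP_*[t_1,t_2,\dots]$ followed by $\varphi$. Setting all $t_j=0$ in $\theta$ gives back $\varphi$. The standard formulas for the right unit give
\begin{equation}\label{eq:theta}
\begin{aligned}
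\theta(v_1)&=\beta^{p-1}+pt_1,\\
\theta(v_2)&=2t_2-3\beta^2t_1-5\beta t_1^2-4t_1^3\qquad\text{if }p=2.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:local}
Let $e_0,\dots,e_n$ be positive integers with $e_r\mid e_{r-1}$ for all $r$, and let $J\subseteq\ZZ[\beta]$ be the ideal generated by the elements $e_s\beta^s$. The sequence is realizable if and only if, for every $1\leq r\leq n$ and every prime $p$ dividing $e_{r-1}/e_r$, there is $w\in BP_*$ of degree $r$ such that
\[
\varphi(w)=e_r\beta^r\qquad\text{and}\qquad\theta(w)\in J\cdot\ZZ_{(p)}[\beta,t_1,t_2,\dots].
\]
\end{prop}
\begin{proof}
Let $I=\kappa^{-1}(J\cdot\ZZ[\beta,b_1,b_2,\dots])$. By Theorems \ref{thm:sequences} and \ref{thm:HS}, the sequence is realizable if and only if the inclusion $\Td(I_r)\subseteq e_r\ZZ\beta^r$ is an equality for all $r\leq n$. This can be tested after localization at each prime $p$. Equality holds for $r=0$. If $p\nmid e_{r-1}/e_r$, then equality at $p$ in degree $r-1$ implies equality at $p$ in degree $r$, by multiplication with $[\PP^1]$. So we fix $r$ and a prime $p\mid e_{r-1}/e_r$, and we show that equality at $p$ in degree $r$ is equivalent to the existence of $w$.

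Let $R$ be a $\ZZ_{(p)}[\beta]$-algebra. The laws over $R$ that are strictly isomorphic to the multiplicative law are exactly those classified by the specializations of $\kappa$ at elements $b_j\in R$. The $p$-typical ones among them are exactly those classified by the specializations of $\theta$ at elements $t_j\in R$. Let $q\colon\LL_{(p)}\to BP_*$ classify the universal $p$-typical law, and let $u\colon BP_*\to\LL_{(p)}$ classify the $p$-typification of the universal law. Then $\theta q$ and $\varphi q$ are specializations of $\kappa$, the map $\kappa u$ is a specialization of $\theta$, and $\Td\circ\,u=\varphi$.

If $w$ exists, it follows that $z=u(w)$ lies in $I_{(p)}$ and satisfies $\Td(z)=e_r\beta^r$.

Conversely, let $z\in I_{(p)}$ be of degree $r$ with $\Td(z)=e_r\beta^r$. Then $\theta(q(z))$ lies in the ideal generated by $J$. The element $\varphi(q(z))$ is obtained from $\kappa(z)$ by substituting a multiple of $\beta^j$ for each $b_j$. Hence it is congruent to $e_r\beta^r$ modulo $e_{r-1}\ZZ_{(p)}\beta^r$. As $p\mid e_{r-1}/e_r$, we can take for $w$ the product of $q(z)$ with a unit of $\ZZ_{(p)}$.
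\end{proof}

\section{Explicit conditions}\label{sec:explicit}

\subsection{Consecutive indices}
Call an element of $\LL_r\otimes\QQ/\ZZ$ \emph{primitive} if it is killed by $s_\omega$ for all $\omega\neq\emptyset$. For $r\geq1$ the primitive elements form the group $\Ext^{1,2r}_{MU_*MU}(MU_*,MU_*)$ on the first line of the Adams--Novikov spectral sequence. By a theorem of Novikov this group is cyclic of order $m_r$; see \cite[Theorem 2.2]{MRW} or \cite[Theorem 5.2.6]{Rav}.

\begin{proof}[Proof of Theorem \ref{thm:explicit}\ref{item:explicit:necessary}]
Let $X$ realize the sequence, and choose $z\in I(X)_r$ with $\Td(z)=e_r\beta^r$. By the Riemann--Roch theorem, $\mu_re_r$ is an integral combination of Chern numbers of $z$. These lie in $I(X)_0=e_0\ZZ$, which gives the first condition in \eqref{eq:conditions}.

Put $m=e_{r-1}/e_r$ and $y=z/e_r$. Then $y\in\LL_r$ by Theorem \ref{thm:HS}. For $\omega\neq\emptyset$, all coefficients of $\kappa(s_\omega z)$ are divisible by $e_{r-1}$, by Lemma \ref{lem:elw}. So $s_\omega y\in m\LL$, again by Theorem \ref{thm:HS}. Thus $y/m$ defines a primitive element. It has order exactly $m$, because $\Td(y)=\beta^r$. Hence $m\mid m_r$.

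Now let $y\in\LL_r$ be such that $y/m_r$ is primitive of order $m_r$. Then the ideal $(m_r,y)$ is invariant. If a prime $p\mid m_r$ divided $\Td(y)$, it would divide all coefficients of $\kappa(y)$. Then $y\in p\LL$ by Theorem \ref{thm:HS}, contrary to the assumption on the order. By Theorem \ref{thm:ideals} and Lemma \ref{lem:elw}, the sequence $(m_r,\dots,m_r,1)$ is realizable.
\end{proof}

\begin{remark}\label{rem:duality}
For odd $r$ the relation $\elw_{r-1}(X)\mid2\elw_r(X)$ has a direct proof over any field. Let $Z\subseteq X$ be integral of dimension $r$. Its dualizing complex has Euler characteristic $\chi(Z,\OO_Z)$. Its class is $(-1)^r[\OO_Z]$ modulo sheaves with smaller support. Hence $\elw_{r-1}(X)$ divides $2\chi(Z,\OO_Z)$. In particular, the sequence $(3,3,3,1)$ does not occur in any characteristic.
\end{remark}

\subsection{Low dimension and large primes}

\begin{proof}[Proof of Theorem \ref{thm:explicit}\ref{item:explicit:sufficient}]
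We verify the criterion of Proposition \ref{prop:local}. Let $p$ divide $e_{r-1}/e_r$. Then $p\mid m_r$, so $r=R(p-1)$ for some integer $R$.

Assume first that $r<p^2-1$, so that $R\leq p$. Take $w=e_rv_1^R$. By \eqref{eq:theta} we have to show that
\[
\nu_p\bigl(e_{j(p-1)}/e_r\bigr)\leq R-j+\nu_p\binom Rj\qquad\text{for }0\leq j<R .
\]
For $j=0$ this follows from $e_0\mid\mu_re_r$. For $j>0$ the left-hand side is at most $\sum_{j(p-1)<s\leq r}\nu_p(m_s)$. This sum equals $R-j$ if $R<p$, and $R-j+1$ if $R=p$. In the latter case $p$ divides $\binom Rj$, so the inequality holds.

Under our assumptions the only remaining cases are $p=2$ and $r\in\{3,4\}$. Put $w_3=v_1^3+\frac{12}5v_2$ and $w_4=v_1^4+8v_1v_2$. By \eqref{eq:theta},
\begin{equation}\label{eq:w}
\begin{aligned}
\theta(w_3)&=\beta^3-\tfrac65\beta^2t_1+\tfrac85(3t_2-t_1^3),\\
\theta(w_4)&=\beta^4-16(\beta^3t_1+4\beta^2t_1^2+5\beta t_1^3-\beta t_2+3t_1^4-2t_1t_2).
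\end{aligned}
\end{equation}
Since $m_3=2$, $\nu_2(\mu_3)=3$ and $\nu_2(\mu_4)=4$, we can take $w=e_rw_r$.
\end{proof}

\subsection{Dimension five}

\begin{proof}[Proof of Theorem \ref{thm:explicit}\ref{item:explicit:five}]
The first five terms of each of the three sequences satisfy \eqref{eq:conditions}. So, by the previous proof, only the case $r=5$, $p=2$ of Proposition \ref{prop:local} has to be examined.

For $(32,16,16,8,2,1)$ take $w=v_1^5$, for which
\[
\theta(w)=\beta^5+10\beta^4t_1+40\beta^3t_1^2+80\beta^2t_1^3+80\beta t_1^4+32t_1^5 .
\]
For $(32,32,8,4,2,1)$ take $w=v_1^2w_3$. By \eqref{eq:w} we have $\theta(w_3)=\beta^3+2A\beta^2+8B$ with $A,B\in\ZZ_{(2)}[t_1,t_2]$. Hence
\[
\theta(w)=\beta^5+2(A+2t_1)\beta^4+4(t_1^2+2At_1)\beta^3+8(At_1^2+B)\beta^2+32Bt_1\beta+32Bt_1^2 .
\]
Thus both sequences are realizable.

Suppose that $(32,32,16,8,2,1)$ is realizable. An element $w$ of degree $5$ with $\varphi(w)=\beta^5$ has the form $v_1^5+a\,v_1^2v_2$ with $a\in\ZZ_{(2)}$. The coefficient of $\beta^2t_2$ in $\theta(w)$ is $2a$. It must be divisible by $e_2=16$, so $8\mid a$. The coefficient of $\beta t_1^4$ is $80-36a$, which is then congruent to $16$ modulo $32$. This contradicts $e_1=32$.
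\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kollar}]
We have $m_r=\mu_r$ for $r\leq2$. So for $n\leq2$ the conditions of Conjecture \ref{conj:kollar} are equivalent to \eqref{eq:conditions}, and Theorem \ref{thm:explicit} applies. For $n\geq3$ the sequence $(3,3,3,1,\dots,1)$ satisfies the conditions of the conjecture, but $e_2\nmid m_3e_3$.

A condition $e_s\mid c\,e_r$ that holds for two sequences also holds for their termwise least common multiple. For $n\geq5$, extend the three sequences of Theorem \ref{thm:explicit}\ref{item:explicit:five} by terms equal to $1$. By Proposition \ref{prop:local}, the first two remain realizable and the third does not.
\end{proof}

\end{document}
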